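# Local Statistics of Polynomials in Wigner Matrices at Exceptional Energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the scaling limit of the eigenvalues of a polynomial in complex Wigner matrices, or of a block correlated random matrix, at energies where the polynomial factorizes and the sine kernel need not appear. We assume only that no irreducible factor is critical, as it would be at a soft edge or a cusp. For a half-integer $\theta\ge1$, the resolvent divided by $N^{\theta}$ converges to a universal Hilbert–Schmidt operator built from independent sine processes, Bessel processes and Gaussian arrays. The main tools are an optimal eigenvector overlap bound for rational observables and an algebraic description of the observables whose overlaps have vanishing variance.

## 1 Introduction

On the scale of their spacing, the bulk eigenvalues of a complex Hermitian random matrix are expected to form the sine process. A demanding test of this principle is provided by linear matrix pencils

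$$K_0\otimes I_N+\sum_{\alpha=1}^d K_\alpha\otimes X_\alpha$$

in independent Wigner matrices, and by the noncommutative polynomials $p(X)$ that they linearize. These models have strongly correlated entries and large zero blocks. Local laws for them were obtained under stability assumptions in [2, 10]. Krüger and Nemish [17] proved the mesoscopic central limit theorem in the bulk for pencils satisfying a weak flatness condition. Guionnet, Huang and Wang [13] recently established bulk universality for every noncomposite polynomial at all but finitely many energies. They leave open the exceptional energies and the composite case.

At an energy $E$ where $p-E$ factorizes, different statistics must be expected. The density of states may diverge there. For matrices with a block variance profile its exponent was found by Krüger and Renfrew [18], and Kargin [16] studied this question for centered pencils. On the microscopic scale, the known results concern particular models. They include the Bessel limit for i.i.d. matrices [26], the Meijer G-kernel for products of Ginibre matrices [19], and the one-point functions of Gaussian matrices with at most three blocks per row [9].

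In this work we determine the local eigenvalue process of an arbitrary polynomial or pencil at every energy where no irreducible factor is critical. Each factor that is singular at $E$ contributes a sine or a Bessel process. The factors are coupled through overlaps of their eigenvectors, which become Gaussian. For instance, if $|a|,|b|<2$, then

$$N^{-2}\big((X_1-a)(X_2-b)(X_1-a)\big)^{-1}\ \longrightarrow\ \mathcal D_1\Big(\mathfrak g\,\mathcal D_2\,\mathfrak g^*-\frac b2\Big)\mathcal D_1 . \tag{1.1}$$

Here $\mathcal D_1,\mathcal D_2$ are diagonal and list the reciprocals of two independent sine processes, and $\mathfrak g$ is an infinite array of standard complex Gaussians. The constant $-b/2$ is a contribution of the macroscopic spectrum that survives in the limit.

Our overlap bound adapts the self-improving argument and the regular observables of [6, 5], together with the moment recursion of [15]. Inserting a small Gaussian component by means of such a bound follows [27]. Gaussian fluctuations of overlaps were proved for Wigner matrices in [7, 4]. Here they come from an approximate invariance under rotations of neighbouring eigenvectors. To show that the limit never degenerates we use Fock space arguments related to [21, 23].

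## 2 Model and results

**The model.** Let $X=(X_1,\dots,X_d)$ be independent Hermitian $N\times N$ matrices. The entries $x_{ij}$, $i\le j$, of each are independent and satisfy

$$\mathbb E x_{ij}=0,\qquad \mathbb E|x_{ij}|^2=\frac1N,\qquad \mathbb E x_{ij}^2=0\ \ (i\neq j),\qquad \mathbb E|\sqrt N x_{ij}|^h\le c_h\ \ (h\in\mathbb N).$$

We also allow pairs $(Y+Y^*)/\sqrt2$, $(Y-Y^*)/(\mathrm i\sqrt2)$, where $Y$ is a complex i.i.d. matrix as in [17]. In all cases the vectors $((X_\alpha)_{ij})_\alpha$, $i\le j$, are independent and have the first two moments of independent GUE matrices.

**Preliminaries on pencils and rational functions.** Let $s=(s_1,\dots,s_d)$ be a free semicircular family with trace $\tau$. Rational functions are elements of the free field in $x_1,\dots,x_d$. Their evaluation at $s$ is injective [22]. An identity between them holds for all matrices at which both sides are defined [8].

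For a pencil $L=L_0+\sum_\alpha L_\alpha x_\alpha$ with $L_\alpha\in\mathbb C^{n\times n}$ and a subspace $U\subset\mathbb C^n$, put $L(U)=\sum_{\alpha\ge0}L_\alpha U$. We call $L$ *full* if $\dim L(U)\ge\dim U$ for all $U$. Otherwise $L(X)$ is never invertible. A full pencil is *irreducible* if equality holds only for $U=0$ and $U=\mathbb C^n$. Two pencils are *equivalent* if they differ by constant invertible factors on both sides. A maximal chain of subspaces with $\dim L(U)=\dim U$ brings a full pencil to block triangular form with irreducible diagonal blocks, its *irreducible factors*. For a polynomial this term refers to its factorization in $\mathbb C\langle x\rangle$.

Let $f$ be an irreducible pencil or polynomial, and let $\mu_f$ be the distribution of $|f(s)|$. We say that $f$ is

- *gapped* if $f(s)$ is invertible;
- of *bulk type* if $\limsup_{\eta\downarrow0}\mu_f([0,\eta])/\eta>0$;
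- *critical* otherwise.

Thus $f$ is critical when $0$ lies in the spectrum of $|f(s)|$ and the density vanishes there.

**Theorem 2.1.** *Let $p$ be a self-adjoint polynomial or a Hermitian pencil, and let $E\in\mathbb R$. In the pencil case assume that $p-E$ is full. Suppose that $p-E$ has no critical irreducible factor and at least one of bulk type. Then there are $\theta\in\{1,\frac32,2,\dots\}$ and a random self-adjoint Hilbert–Schmidt operator $\mathcal T$, almost surely of infinite rank, such that the eigenvalues $\lambda_i$ of $p(X)$ satisfy*

$$\sum_i\delta_{N^{\theta}(\lambda_i-E)}\ \longrightarrow\ \sum_j\delta_{1/\chi_j}$$

*in distribution for the vague topology. Here $\chi_j$ are the nonzero eigenvalues of $\mathcal T$. The exponent $\theta$ and the law of $\mathcal T$ depend only on $p$ and $E$.*

This is a special case of a result on rational functions. Let $\mathfrak B$ consist of the entries of inverses of pencils that are invertible at $s$. It is a $*$-algebra containing the polynomials. Let $\mathfrak A$ be the algebra generated by $\mathfrak B$ and the entries of inverses of irreducible pencils of bulk type.

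**Theorem 2.2.** *Let $r\in M_n(\mathfrak A)\setminus M_n(\mathfrak B)$, and define $\theta$ and $\mathcal T$ as in Section 3.4. Then $r(X)$ is defined with probability tending to one. With $\mathcal T_N=N^{-\theta}r(X)$, the traces of all words of length at least two in $\mathcal T_N,\mathcal T_N^*$ converge jointly in distribution to the traces of the same words in $\mathcal T,\mathcal T^*$. The operator $\mathcal T$ is Hilbert–Schmidt and almost surely has infinite rank.*

In particular, if $p$ is not self-adjoint but its factors are as in Theorem 2.1, then $N^\theta$ times the smallest singular value of $p(X)-E$ converges in distribution to $1/\|\mathcal T\|\in(0,\infty)$.

**Remark 2.3 (Scope).** If $p-E$ is irreducible, the construction gives the sine process, in agreement with [13]. A full pencil without constant term has no critical factor. Indeed, each of its irreducible factors is equivalent to a doubly stochastic one [14], whose singular values follow the quarter-circle law. So Theorem 2.1 applies at the origin to all block variance profiles without an atom there. We do not treat critical factors or the real symmetry class.

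**Structure of the proof.** Section 3 expands $r$ into chains of inverses and constructs $\mathcal T$. Section 4 estimates products of resolvents. In Section 5 we add a small Gaussian component, identify the limits of eigenvalues and overlaps, and prove both theorems. The analysis of the Dyson equation and the cumulant expansion are deferred to Appendices A and B.

## 3 The limiting operator

### 3.1 Notation and the Dyson equation

Fix $r$. By Lemma A.1 there are finitely many pairwise inequivalent irreducible pencils $S_a$ of bulk type and size $n_a$, with the following properties. Their inverses generate the entries of $r$ over $\mathfrak B$, and $S_a^*=S_{a^*}$ for an involution $a\mapsto a^*$.

Let $P_a$ be the coordinate projections of $\mathbb C^m=\bigoplus_a\mathbb C^{n_a}$. We call their linear combinations *block scalar*. Let

$$\mathsf S=K_0+\sum_{\alpha\geq1} K_\alpha x_\alpha$$

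be the Hermitian pencil with $S_a$ in block $(a,a^*)$ and zeros elsewhere. Then $P_a\mathsf S=\mathsf SP_{a^*}$. Hence $P_a$ commutes with functions of $\mathsf S^2$, and $P_a\pm P_{a^*}$ commutes or anticommutes with $\mathsf S$.

Put $\mathcal G(z)=(\mathsf S(s)-z)^{-1}$. We let $\tau$ act entrywise and write $\langle A\rangle=\operatorname{Tr}\tau(A)$. The matrix $M(z)=\tau(\mathcal G(z))$ solves the Dyson equation

$$M(z)^{-1}=K_0-z-\Gamma[M(z)],\qquad \Gamma[R]=\sum_{\alpha\ge1} K_\alpha RK_\alpha . \tag{3.1}$$

Like every resolvent of a pencil with this block symmetry, it satisfies $\operatorname{Tr}P_aM=\operatorname{Tr}P_{a^*}M$. The following is proved in Appendix A.

**Proposition 3.1.**

1. *$M(z)$ is Lipschitz on a half-disc $\{|z|\le c_0,\ \operatorname{Im}z>0\}$. With $M_\pm=M(\pm\mathrm i0)$, the matrix $\rho=\operatorname{Im}M_+$ is positive definite.*
2. *If $M_1,M_2\in\{M_+,M_-\}$ and $R=M_1\Gamma[R]M_2$, then $R=A\rho$ with $A$ block scalar.*
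3. *If $\operatorname{Tr}P_aR=\operatorname{Tr}P_{a^*}R$ for all $a$, then $\|R\|\lesssim\|R-M_+\Gamma[R]M_+\|$.*

Set $Y=\Gamma[\rho]$ and $\rho_a=\operatorname{Tr}P_a\rho$. The imaginary part of (3.1) reads $\rho=M_\pm YM_\pm^*$. Both $\rho$ and $Y$ commute with every $P_a$.

### 3.2 Regular observables

Let $\partial_\alpha$ be the free difference quotient and $\Delta_\alpha=(\tau\otimes\mathrm{id})\partial_\alpha$. On the Fock space $L^2(\tau)$ we have $s_\alpha=l_\alpha+l_\alpha^*$, and $\Delta_\alpha$ is the annihilation operator $l_\alpha^*$. Therefore

$$b=\tau(b)+\sum_\alpha(x_\alpha-\Delta_\alpha)\Delta_\alpha b,\qquad \|b\|_2^2=\|\tau(b)\|_2^2+\sum_\alpha\|\Delta_\alpha b\|_2^2. \tag{3.2}$$

Any finite subset of $\mathfrak B$ lies in the span $\mathfrak V$ of $1$, the $x_\alpha$ and the entries of $T^{-1}$, for a Hermitian pencil $T$ invertible at $s$. We have $\partial_\alpha\mathfrak V\subset\mathfrak V\otimes\mathfrak V$. We work in the finite-dimensional spaces $\mathfrak L=M_m(\mathfrak V)$. On each of them, $\sum_{|I|=k}\|\Delta_Ib\|_2^2$ decays exponentially in $k$, where $I$ runs over words.

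By (3.2) and the free Schwinger–Dyson equation, $m_z(b)=\tau(b\,\mathcal G(z))$ satisfies

$$m_z(b)=\tau(b)M(z)-\sum_\alpha m_z(\Delta_\alpha b)K_\alpha M(z). \tag{3.3}$$

Since $\sum_\alpha K_\alpha M_\pm YM_\pm^*K_\alpha=Y$, the sums $\sum_{|I|=k}\|(KM_\pm)_I\|^2$ are bounded in $k$. By Cauchy–Schwarz, the Neumann series for the linear system (3.3) converges when $M(z)$ is close to $M_\pm$. Thus $m_z(b)$ is Lipschitz up to $z=\pm\mathrm i0$, with limits $m_\pm(b)$. Define

$$\varrho(b)=\frac{m_+(b)-m_-(b)}{2\mathrm i},\qquad \varphi_a(b)=\frac{\operatorname{Tr}\varrho(P_ab)}{\rho_a}.$$

We call $b\in M_m(\mathfrak B)$ *regular* if $\varphi_a(b)=0$ for all $a$. Every $b$ is the sum of $\sum_a\varphi_a(b)P_a$ and a regular element. Regularity is preserved by adjoints and by multiplication with block scalars. Since $\mathsf S\operatorname{Im}\mathcal G(\mathrm i\eta)=\eta\operatorname{Re}\mathcal G(\mathrm i\eta)$, all elements of

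$$\mathfrak J=\mathsf S\,M_m(\mathfrak B)+M_m(\mathfrak B)\,\mathsf S$$

are regular.

Choose two signs, and let $M_1\in\{M_\pm\}$ and $m_2\in\{m_\pm\}$ be the corresponding objects, with $M_2=m_2(1)$. For $b\in\mathfrak L$ write $\Omega_\alpha=\Delta_\alpha b$ and put

$$\mathcal Lb=b-\tau(b)+\sum_\alpha K_\alpha M_1\Omega_\alpha+\sum_\alpha m_2(\Omega_\alpha)K_\alpha,\qquad \mathcal Kb=\sum_\alpha K_\alpha\rho\,\Omega_\alpha .$$

We call $b$ *admissible* if $\mathcal Kb$ is regular.

**Lemma 3.2.** *If $b$ is admissible, then $\mathcal Lb$ is regular. Every regular element of $\mathfrak L$ equals $\mathcal Lb+\mathsf SC$ with $b\in\mathfrak L$ admissible and $C$ constant.*

*Proof.* Subtracting (3.3) at $\pm\mathrm i0$ and taking the trace gives $\operatorname{Tr}\varrho(\mathcal Lb)=0$ for the signs $(+,-)$. Changing either sign adds $\pm2\mathrm i\operatorname{Tr}\varrho(\mathcal Kb)=0$. For $Z=P_a\pm P_{a^*}$ we have $Z\mathcal Lb=\mathcal L'(Zb)$, where $\mathcal L'$ has the same or the opposite first sign. As $Zb$ is admissible, the first claim follows.

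The map $b\mapsto b+\sum K_\alpha M_1\Delta_\alpha b$ is invertible on $\mathfrak L$ by the Neumann series above. So $\mathcal L$ is onto modulo constants. For constant $C$,

$$\mathcal K(\mathsf SC)=YC,\qquad \mathcal L(\mathsf SC)=\mathsf SC-\mathcal MC,\qquad \mathcal MC:=M_1^{-1}C-\Gamma[CM_2].$$

Adding a suitable $\mathsf SC$ makes any $b$ admissible. It therefore remains to represent regular constants.

By the first claim, $\mathcal M$ maps $\{C:\ YC\text{ regular}\}$ into the regular constants. The dimensions agree, so it suffices to prove injectivity. If $\mathcal MC=0$, then Proposition 3.1(2) gives $CM_2=A\rho$, that is, $C=AM_2^*Y$ with $A=\sum c_aP_a$. Regularity of $YC$ means $c_a\operatorname{Tr}(P_aY\rho YM_2^*)=0$. This trace has imaginary part $\mp\operatorname{Tr}(P_aY\rho Y\rho)\ne0$, so $C=0$. ∎

### 3.3 Observables with vanishing variance

For regular $b,b'$ and $\mathcal G=\mathcal G(\mathrm i\eta)$ define

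$$\sigma(b,b')=\lim_{\eta\downarrow0}\langle\operatorname{Im}\mathcal G\,b\operatorname{Im}\mathcal G\,b'\rangle,\qquad \nu(b,b')=\sum_a\frac{P_a}{\rho_a}\lim_{\eta\downarrow0}\langle P_a\operatorname{Im}\mathcal G\,b\operatorname{Re}\mathcal G\,b'\rangle .$$

The existence of these limits is shown in the proof of Proposition 4.2.

**Lemma 3.3.**

1. *If $c\in M_{n\times m}(\mathfrak B)$ and $\operatorname{Tr}\varrho(c^*c)=0$, then $c\in M_{n\times m}(\mathfrak B)\,\mathsf S$.*
2. *If $b$ is regular and $\sigma(b,b^*)=0$, then $b\in\mathfrak J$.*

*Proof.* (1) By Lipschitz continuity, $\|c\,\mathcal G\|_2^2=\eta^{-1}\operatorname{Im}\operatorname{Tr}m_{\mathrm i\eta}(c^*c)$ is bounded. Hence $c\,\mathcal G$ converges in $L^2$ to $\gamma=c\,\mathsf S^{-1}$. The product rule gives

$$\Delta_\alpha(c\,\mathcal G)=\big(\Delta_\alpha c-m_{\mathrm i\eta}(c)K_\alpha\big)\mathcal G . \tag{3.4}$$

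Passing to the limit, all $\Delta_I\gamma$ lie in the finite-dimensional space $M_{n\times m}(\mathfrak V)\mathsf S^{-1}$.

Let $\vec\gamma$ be a basis of the span of their entries. Then $\Delta_\alpha\vec\gamma=t_\alpha\vec\gamma$ for matrices $t_\alpha$, and $\sum_{|I|=k}\|t_I\|^2\to0$. By (3.2),

$$\Big(1-\sum t_\alpha s_\alpha+\sum t_\alpha^2\Big)\vec\gamma=\tau(\vec\gamma).$$

The pencil on the left equals $(1-\sum t_\alpha l_\alpha^*)(1-\sum t_\alpha l_\alpha)$, and both factors are invertible by Neumann series. Thus $\gamma$ has entries in $\mathfrak B$.

(2) Let $f=\mathcal Gb\,\mathcal G$, so that $\eta^2\|f\|_2^2\to\sigma(b,b^*)=0$. Write $M=M(\mathrm i\eta)$ and $A_\alpha=-MK_\alpha$. The space $\mathfrak L\mathcal G$ is stable under constant left factors and, by (3.4), under $\Delta_\alpha$. Moreover $\Delta_\alpha f-A_\alpha f\in\mathfrak L\mathcal G$.

Let $f^\perp=f-c_\eta\mathcal G$ be the component of $f$ orthogonal to $\mathfrak L\mathcal G$. Then $\Delta_\alpha f^\perp=A_\alpha f^\perp+e_\alpha$ with $e_\alpha\in\mathfrak L\mathcal G$, and this sum is orthogonal. Use the norm $\|h\|_Y=\|Y_\eta^{1/2}h\|_2$ with $Y_\eta=\eta+\Gamma[\operatorname{Im}M]\gtrsim1$. By (3.1), $\sum A_\alpha^*Y_\eta A_\alpha=Y_\eta-\eta$. The second identity in (3.2) becomes

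$$\|\tau(f^\perp)\|_Y^2+\sum_\alpha\|e_\alpha\|_Y^2=\eta\|f^\perp\|_2^2\le\eta\|f\|_2^2 .$$

The first identity in (3.2), combined with (3.1), gives

$$M(\mathsf S-\mathrm i\eta)f^\perp=\tau(f^\perp)+\sum_\alpha(l_\alpha-A_\alpha)e_\alpha .$$

The left side is $M(b-(\mathsf S-\mathrm i\eta)c_\eta)\mathcal G$, and $\|c_\eta\mathcal G\|_2\le\|f\|_2$. Hence $h_\eta=b-\mathsf Sc_\eta$ satisfies $\eta\|h_\eta\mathcal G\|_2^2\lesssim\eta^2\|f\|_2^2\to0$.

For $h$ in the finite-dimensional space $\mathfrak L+\mathsf S\mathfrak L$,

$$\operatorname{Tr}\varrho(h^*h)\le\eta\|h\mathcal G\|_2^2+C\eta\|h\|_2^2\lesssim\eta\|h\mathcal G\|_2^2 .$$

So the distance from $b$ to $\mathsf S\mathfrak L$ in the seminorm $\operatorname{Tr}\varrho(h^*h)^{1/2}$ is zero. This distance is attained, and (1) completes the proof. ∎

### 3.4 Chains and the definition of $\mathcal T$

Choose a basis of a complement of $\mathfrak J$ in the regular elements, with each basis element supported in one block. We call these elements *links*. Likewise choose a basis of a complement of $M_{n\times m}(\mathfrak B)\mathsf S$ in $M_{n\times m}(\mathfrak B)$, with each element supported in one block column. We call these *ends*. A *chain* is an expression

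$$\mathfrak c=c\,\mathsf S^{-\ell_0}b_1\mathsf S^{-\ell_1}\cdots b_k\mathsf S^{-\ell_k}\,\tilde c^{\,*},\qquad k\ge0,\quad \ell_i\ge1,$$

with links $b_i$, ends $c,\tilde c$ and matching blocks. Its *weight* is $\sum_i\ell_i-k/2$.

The function $r$ is a sum of products of copies of $\mathsf S^{-1}$ and matrices over $\mathfrak B$. Split each inner matrix into a block scalar, links and an element of $\mathfrak J$. Split the outer matrices in the same way into ends and multiples of $\mathsf S$. Terms containing $\mathsf S$ cancel a factor $\mathsf S^{-1}$. By induction on the number of such factors,

$$r=r_0+\sum_{\mathfrak c}\gamma_{\mathfrak c}\,\mathfrak c,\qquad r_0\in M_n(\mathfrak B), \tag{3.5}$$

with finitely many distinct chains and $\gamma_{\mathfrak c}\neq0$. Let $\theta$ be the largest weight that occurs.

The limit is built on the Hilbert space with basis $e_{a,j}$, $j\in\mathbb N$, from the following ingredients.

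*Points.* The sequences $\omega_{a,j}=\omega_{a^*,j}$ are ordered by modulus and are independent for different sets $\{a,a^*\}$. If $a=a^*$, they form the sine process of density $\rho_a/\pi$. If $a\ne a^*$, then $(\rho_a\omega_{a,j})_j$ is the limit of $N$ times the singular values of a complex Ginibre matrix with entry variance $1/N$. That is, the points $(2\rho_a\omega_{a,j})^2$ form the Bessel process with parameter $0$ [12]. For $y\ge1$ define the trace class operator

$$\mathcal D_y\,e_{a,j}=\Big(\frac1{\omega_{a,j}}-\frac{\omega_{a,j}}{\omega_{a,j}^2+y^2}\Big)e_{a^*,j}.$$

*Gaussian arrays.* The centered, jointly Gaussian arrays $\mathfrak g(b)$ are independent of the points, linear in $b$, and satisfy $\mathfrak g(b^*)=\mathfrak g(b)^*$. Their only nonzero covariances are

$$\mathbb E\,\mathfrak g(b)_{(a,j),(a',j')}\,\mathfrak g(b')_{(a',j'),(a,j)}=\frac{\sigma(P_abP_{a'},b')}{\rho_a\rho_{a'}}. \tag{3.6}$$

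*Ends.* The span of the ends in (3.5) carries the form $\sum_a\varphi_a(c^*\tilde c)$. It is an inner product by Lemma 3.3(1).

For a chain $\mathfrak c$, start from the product

$$\mathcal D_y^{\ell_0}\mathfrak g(b_1)\mathcal D_y^{\ell_1}\cdots\mathfrak g(b_k)\mathcal D_y^{\ell_k}.$$

Let $\hat{\mathfrak c}_y$ be the sum of this product and of all products obtained by replacing non-overlapping subwords $\mathfrak g(b_i)\mathcal D_y\mathfrak g(b_{i+1})$, with $\ell_i=1$, by $\nu(b_i,b_{i+1})$. Define

$$\mathcal T=\lim_{y\to\infty}\ \sum_{\mathfrak c\text{ of weight }\theta}\gamma_{\mathfrak c}\,|c\rangle\langle\tilde c|\otimes\hat{\mathfrak c}_y . \tag{3.7}$$

We show in Section 5.4 that the limit exists in probability in Hilbert–Schmidt norm. In example (1.1), freeness gives variance one in (3.6), and $\nu=\operatorname{Re}\tau\big((s_2-b-\mathrm i0)^{-1}\big)=-b/2$ on the first block.

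**Lemma 3.4.** *$\mathcal T$ almost surely has infinite rank.*

*Proof.* Let $k$ be the largest number of links in a chain of weight $\theta$. Using the basis dual to the ends, isolate the chains that have the same ends as one such chain. If $k=0$, we obtain a nonzero multiple of a block of $\mathcal D_\infty^\theta$, and we are done.

Otherwise choose $R$ disjoint sequences of distinct labels $j_0,\dots,j_k$. Consider the $R\times R$ minor whose rows are given by the first labels and whose columns by the last labels. Regard its entries as polynomials in the Gaussian variables whose two labels are consecutive in one of the sequences. Their degree is at most $k$. The part of degree $k$ is a diagonal matrix with entries

$$\sum_{\mathfrak c\text{ with }k\text{ links}}\gamma_{\mathfrak c}\prod_{i=0}^k\omega_{a_i,j_i}^{-\ell_i}\prod_{i=1}^k\mathfrak g(b_i)_{j_{i-1},j_i},$$

where the blocks $a_i$ are determined by $\mathfrak c$. By Lemma 3.3(2), these Gaussian variables have a nondegenerate joint law. Different sequences of links therefore give linearly independent monomials.

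The coefficient of one of these monomials is a nonzero polynomial in the reciprocals of $k+1$ distinct points. It is almost surely nonzero, because the point processes have absolutely continuous correlation measures. So the minor is a nonzero polynomial in Gaussian variables and is almost surely nonzero. ∎

## 4 Products of resolvents

### 4.1 Notation and the local law

We write $A\prec B$ if $\mathbb P(|A|>N^\varepsilon B)\le N^{-D}$ for all $\varepsilon,D>0$ and large $N$. Let $\mathbf S=\mathsf S(X)$ and $G(z)=(\mathbf S-z)^{-1}$. For matrices put $\langle A\rangle=N^{-1}\operatorname{Tr}A$, and let $g(z)$ be the normalized partial trace of $G(z)$ over $\mathbb C^N$. Elements of $\mathfrak B$ are evaluated at $X$ without change of notation.

We use the local law away from the spectrum ([2, Theorem 4.7 and Lemma B.1], [11, Theorem 2.1]). Let $T$ be a Hermitian pencil and let $z$ have a fixed positive distance from the spectrum of $T(s)$. Then $\|(T(X)-z)^{-1}\|\prec1$. The entries of this resolvent are within $O_\prec(N^{-1/2})$ of their free limits, and its partial trace is within $O_\prec(N^{-1})$. In particular,

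$$\|c\|\prec1,\qquad N^{-1}\operatorname{Tr}c-\tau(c)\prec N^{-1}\qquad(c\in\mathfrak B). \tag{4.1}$$

Put $t_*=N^{-3/4}$. A *nearby pencil* is a Hermitian pencil with the block symmetry of $\mathsf S$ whose coefficients differ from $K_0,K_\alpha$ by $O(t_*)$. It may also contain additional independent GUE variables with coefficients $O(\sqrt{t_*})$. Its Dyson solution satisfies Proposition 3.1(1) and differs from $M$ by $O(t_*)$ at the origin; see Appendix A. The first claim of Lemma 3.2 holds with the same proof, and the second is an open condition.

All results of this section therefore hold uniformly for nearby pencils, with their own notion of regularity. An element that is regular for $\mathsf S$ becomes regular for a nearby pencil after subtracting a block scalar of size $O(t_*)$. This changes the left sides in Proposition 4.2 by a relative amount $O_\prec(N^{-1/4})$, and we do not mention it again.

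Define $D_\eta=(\mathbf S^2+\eta^2)^{-1/4}$ and $D=D_{1/N}$.

**Lemma 4.1.** *For $\delta>0$, $|z|\le c_0$ and $|\operatorname{Im}z|\ge N^{-1+\delta}$,*

$$\max_{i,j}\|G_{ij}(z)-\delta_{ij}M(z)\|\prec(N|\operatorname{Im}z|)^{-1/2}.$$

*Moreover $\operatorname{Tr}D^2\prec N$, and $\|Dc\,(v\otimes e_i)\|\prec1$ for $c\in M_m(\mathfrak B)$ and unit vectors $v\in\mathbb C^m$.*

*Proof.* Let $\Lambda$ be the left side and $\Psi$ the right side. While $\Lambda$ is below a small constant, the Schur complement formula, the large deviation bounds and the Ward identity give, as in [2],

$$G_{ij}=O_\prec(\Psi)\quad(i\ne j),\qquad G_{ii}^{-1}=K_0-z-\Gamma[g]+O_\prec(\Psi).$$

Thus $G_{ii}-M=M\Gamma[g-M]M+O(\Lambda^2)+O_\prec(\Psi)$. Average over $i$. Since $\operatorname{Tr}P_ag=\operatorname{Tr}P_{a^*}g$ exactly, Proposition 3.1(3) applies once $c_0$ is small enough. It yields $\Lambda\le C\Lambda^2+O_\prec(\Psi)$. A continuity argument starting at $z=\mathrm ic_0$ proves the first bound.

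For $\eta=N^{-1+\delta}$ we have $D^2\le N^\delta D_\eta^2$ and $D_\eta^2\lesssim1+\sum_y\operatorname{Im}G(\mathrm iy)$, with the sum over dyadic $y\in[\eta,c_0]$. This gives $\operatorname{Tr}D^2\prec N$ and reduces the last claim to $(c^*G(\mathrm iy)c)_{ii}\prec1$.

The matrix $c^*Gc$ is a corner of the inverse of a block triangular pencil with diagonal $T,\ \mathsf S-\mathrm iy,\ T$. The $(i,i)$ entry of this inverse is the inverse of a block triangular Schur complement. Its diagonal blocks $(T^{-1})_{ii}$ and $G_{ii}$ are $O_\prec(1)$. The off-diagonal blocks of the Schur complement are quadratic forms of row $i$ in the inverse of the minor. That inverse has trace norm $O_\prec(N)$, so these forms are $O_\prec(1)$ by the large deviation bounds. ∎

### 4.2 Estimates for regular observables

Fix a small $\delta>0$ and put

$$\eta=N^{-1+\delta},\qquad \Psi=(N\eta)^{-1/2},\qquad \mathcal Z=\{\pm\mathrm iy:\ \eta\le y\le\Psi\}.$$

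**Proposition 4.2.** *Let $b,b'$ be regular and $z,z_1,z_2\in\mathcal Z$. Then*

$$\|DbD\|_{\rm HS}\prec\sqrt N,\qquad \|D_\eta bD_\eta\|\prec\sqrt N\,\Psi^{1/16}, \tag{4.2}$$

$$\langle bG(z)\rangle-\langle b\,\mathcal G(z)\rangle\prec N^{-1/2}\Psi^{1/4}, \tag{4.3}$$

$$\langle G(z_1)bG(z_2)b'\rangle=\sigma^{\epsilon_1\epsilon_2}(b,b')+O_\prec(\Psi^{1/4}). \tag{4.4}$$

*Here $\epsilon_i=\operatorname{sign}\operatorname{Im}z_i$, and $\sigma^{\epsilon_1\epsilon_2}(b,b')=\lim_{y\downarrow0}\langle\mathcal G(\epsilon_1\mathrm iy)b\,\mathcal G(\epsilon_2\mathrm iy)b'\rangle$.*

*Proof.* **Step 1: the expansion.** Suppose that

$$\|D_\eta bD_\eta\|_{\rm HS}\prec\sqrt{N\psi}\qquad\text{for all regular }b\in\mathfrak L, \tag{4.5}$$

with a deterministic $\psi\ge1$. For any matrix with $\|c\|\prec1$, Lemma 4.1 gives

$$\|D_\eta cD_\eta\|_{\rm HS}\prec N\Psi,\qquad \|D_\eta cD_\eta\|\prec N\Psi^2 . \tag{4.6}$$

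So (4.5) holds with $\psi=N\Psi^2$. Each $G_j=G(z_j)$, $z_j\in\mathcal Z$, equals $D_\eta^2$ times a bounded function of $\mathbf S$. A trace with at least two insertions between resolvents is therefore bounded by the product of the norms (4.5) and (4.6), at least two of them being Hilbert–Schmidt norms.

Let $k\in\{1,2,4\}$ and let $b_1,\dots,b_k$ be regular. Put

$$R=G_2b_2\cdots G_kb_kG_1,\qquad \Lambda=N^{k/2-1}\psi^{k/2},$$

with $R=G_1=G_2$ if $k=1$. By Lemma 3.2 write $b_1=\mathcal Lb+\mathsf SC$, using the signs of $z_1$ and $z_2$. By (3.2),

$$\langle(b-\tau(b))R\rangle=\sum_\alpha\langle X_\alpha\Omega_\alpha R\rangle-\sum_\alpha\langle(\Delta_\alpha\Omega_\alpha)R\rangle .$$

Write the first sum as $U$ plus the terms that Gaussian integration by parts in $X_\alpha$ would produce. We call these terms *contractions*.

A contraction with a resolvent inserts the two legs of the tensor $\sum_{\alpha,i,j}E_{ij}\Omega_\alpha\otimes E_{ji}K_\alpha$, where $E_{ij}$ are the matrix units of $\mathbb C^{m\times m}$. The value of $\varphi_a\otimes\varphi_{a'}$ on this tensor is $\delta_{a'a^*}\varphi_a(\mathcal Kb)/\rho_a=0$. Hence

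$$\sum_{\alpha,i,j}E_{ij}\Omega_\alpha\otimes E_{ji}K_\alpha=\sum F\otimes F', \tag{4.7}$$

where each of $F,F'$ is regular or block scalar, and at least one of the two is regular.

**Step 2: the contractions.** There are three kinds.

(a) Contractions with $\Omega_\alpha$ cancel $\sum\langle(\Delta_\alpha\Omega_\alpha)R\rangle$ up to $O_\prec(\Lambda\Psi)$, by (4.1).

(b) The contraction with $G_j$ is $-\sum\langle FG_2\cdots G_j\rangle\langle F'G_j\cdots G_1\rangle$. If both traces contain at least two resolvents, there are at least $k$ regular insertions and at most one other. The term is then $O_\prec(N^{-2}(N\psi)^{k/2}N\Psi)=O_\prec(\Lambda\Psi)$. For $j=2$ and $j=1$ one factor contains a single resolvent. Replacing it by its free value produces the last two terms of $\mathcal Lb$, evaluated at $z_1,z_2$ rather than at $\pm\mathrm i0$.

(c) The contraction with $b_j$ is a sum of products of two traces. Each has one bounded insertion, and together they have $k-2$ regular ones. For $k=4$ it is $O_\prec(\Lambda\Psi)$. For $k=2$ it is a sum of terms $\langle cG_1\rangle\langle c'G_2\rangle$ with $c,c'\in M_m(\mathfrak B)$.

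Next, $G_1\mathbf S=1+z_1G_1$ turns $\langle\mathsf SCR\rangle$ into $z_1\langle CR\rangle$ plus a trace with $k-1$ resolvents. The latter is constant for $k=1$, equals $\langle b_2CG_2\rangle$ for $k=2$, and is $O_\prec(\Lambda\Psi)$ for $k=4$.

The term $z_1\langle CR\rangle$ and the replacement of $z_1,z_2$ by $\pm\mathrm i0$ in $\mathcal L$ both give $\langle cR\rangle$ with $c\in\mathfrak L$ of size $O(y)$, where $y=\max(|z_1|,|z_2|)\le\Psi$. Since $\|D_{|z_1|}cD_{|z_2|}\|_{\rm HS}\prec y\sqrt{N/y}$, this is $O_\prec(\Lambda\Psi^{1/2})$ for $k\ge2$.

Finally, let $q$ be $\langle b_1R\rangle$ minus a deterministic number. Lemma B.1 states that

$$q=U+O_\prec(\Lambda')\quad\Longrightarrow\quad q\prec\Lambda'+\Lambda\Psi^{1/4}. \tag{4.8}$$

**Step 3: one resolvent.** Let $k=1$, and suppose that $\langle bG\rangle-\langle b\,\mathcal G\rangle\prec\Xi$ for all regular $b\in\mathfrak L$. This is true for $\Xi=1$. Subtract the free identity (3.3) from the expansion.

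The linear part of (b) completes $\mathcal Lb$. Its quadratic part is $O_\prec(\Xi\Psi)$, by (4.7) and Lemma 4.1, because $F'$ is constant. The terms $\langle cR\rangle$, minus their free values, are $O_\prec(y\Xi+y(Ny)^{-1/2})$. Thus (4.8) improves $\Xi$ to $\Xi\Psi+\Lambda\Psi^{1/4}$. Iterating,

$$\langle bG\rangle-\langle b\,\mathcal G\rangle\prec\sqrt{\psi/N}\,\Psi^{1/4}. \tag{4.9}$$

Taking $\psi=N\Psi^2$ and an arbitrary $\mathfrak L$, we also get $\langle cG\rangle-\langle c\,\mathcal G\rangle\prec\Psi$ for every $c\in M_m(\mathfrak B)$.

**Step 4: two and four resolvents.** Consider the error made in (b) by replacing a single-resolvent factor by its free value. If that factor has a regular insertion, the error is $O_\prec(\sqrt{\psi/N}\cdot(N\psi)^{(k-1)/2}\Psi)=O_\prec(\Lambda\Psi)$ by (4.9) and (4.6). Otherwise the other insertion is regular, and the error is again $O_\prec(\Psi\Lambda)$. By (4.8),

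$$\langle b_1R\rangle=\sigma^{\epsilon_1\epsilon_2}+O_\prec(\psi\Psi^{1/4})\quad(k=2),\qquad \langle b_1R\rangle\prec N\psi^2\Psi^{1/4}\quad(k=4). \tag{4.10}$$

Here $\sigma^{\epsilon_1\epsilon_2}$ denotes the free value at $\pm\mathrm i0$ of the single-resolvent terms left over in Step 2.

To identify this constant, repeat the expansion in the free model with $|z_1|=|z_2|=y$. There it is exact, and

$$\langle\mathcal G_1b_1\mathcal G_2b_2\rangle=\sigma^{\epsilon_1\epsilon_2}+O(y)+\langle\mathcal G_1c\,\mathcal G_2b_2\rangle,\qquad \|c\|\lesssim y .$$

By the resolvent identity, $\langle\mathcal G_1P_a\mathcal G_2b_2\rangle$ is a combination of difference quotients of $\operatorname{Tr}m_z(b_2(P_a\pm P_{a^*}))$. These are bounded, since $m_z$ is Lipschitz and $b_2$ is regular. The regular part of $c$ can be absorbed into the left side. So the free limit exists and equals $\sigma^{\epsilon_1\epsilon_2}$.

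**Step 5: conclusion.** We have $D_\eta^2\lesssim\Psi^{-1}+\sum_y\operatorname{Im}G(\mathrm iy)$, with the sum over dyadic $y\in[\eta,\Psi]$. So the first estimate in (4.10) improves $\psi$ in (4.5) to $\Psi^{-2}+\psi\Psi^{1/4}$. Iterating gives $\psi=N^\delta$. Since $D^2\le N^\delta D_\eta^2$ and $\delta$ is arbitrary, the first bound in (4.2) follows.

We may now take $\psi=1$, which gives (4.3) and (4.4). The case $k=4$ bounds the Schatten 4-norm of $(\operatorname{Im}G(\mathrm iy))^{1/2}b\,(\operatorname{Im}G(\mathrm iy'))^{1/2}$ by $\sqrt N\Psi^{1/16}$. The term $\Psi^{-1}$ contributes $\|\Psi^{-1/2}bD_\eta\|\prec\sqrt{N\Psi}$. This proves the second bound in (4.2). ∎

Define the weighted norm $\|A\|_w=N^{-1}\|DAD\|_{\rm HS}$. For bounded $c$ and regular $b$ we have shown

$$\|c\|_w\prec1,\qquad \|\sqrt N\,b\|_w\prec1. \tag{4.11}$$

Compare $G(\pm\mathrm iy/N)$ with $G(\mathrm i\eta)$ by the resolvent identity, use (4.3) and (4.11), and let $\delta\downarrow0$. For $0<y\lesssim1$ this gives

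$$g(\pm\mathrm iy/N)=M_++\sum_a\zeta_aP_a\rho+O_\prec\big(N^{-1/2}(1+y^{-1})\big), \tag{4.12}$$

where $\zeta_a=\operatorname{Tr}P_a(g-M_+)/\rho_a=\zeta_{a^*}$ and $\zeta_a\prec1+y^{-1}$.

## 5 Proof of the main results

### 5.1 Adding a Gaussian component

Let $W=\mathbf S-K_0$. Let $W^\circ$ be an independent Hermitian Gaussian matrix supported on the blocks $(a,a^*)$. These blocks are GUE for $a=a^*$ and Ginibre otherwise, independent up to symmetry, with entry variance $v_a/N$, where

$$v_a=\rho_a^{-2}\operatorname{Tr}\big(P_{a^*}\rho\,\Gamma[P_a\rho]\big)>0 .$$

Its self-energy is $\Gamma^\circ[R]=\sum_av_aP_{a^*}\operatorname{Tr}(P_aR)$. By the choice of $v_a$, the constants $(\Gamma^\circ-\Gamma)[P_a\rho]$ are regular. Equivalently, the contraction tensor of $\Gamma^\circ-\Gamma$ has the form (4.7). For $0\le t\le t_*$ define the nearby pencil

$$\mathbf S_t=K_0+t(\Gamma^\circ-\Gamma)[\operatorname{Re}M_+]+\sqrt{1-t}\,W+\sqrt t\,W^\circ .$$

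The links remain evaluated at $X$.

Let $\kappa=N^{-\varepsilon}$. A *loop* is a trace $\operatorname{Tr}(\hat G_1E_1\cdots\hat G_kE_k)$ with $k\ge2$. Here $\hat G_i=N^{-1}(\mathbf S_t\pm\mathrm i\kappa/N)^{-1}$, and each $E_i$ is a block scalar or $\sqrt N$ times a regular element.

**Lemma 5.1.** *Let $\Phi$ be a smooth function, with bounded derivatives, of finitely many loops. Then*

$$|\mathbb E\Phi_{t_*}-\mathbb E\Phi_0|\lesssim N^{-1/4+C\varepsilon},$$

*where $C$ depends only on the lengths of the loops.*

*Proof.* We show that $\frac{d}{dt}\mathbb E\Phi=O(N^{1/2+C\varepsilon})$. A trace with $k\ge2$ insertions is at most $\kappa^{-k}\prod\|E_i\|_w$. By (4.11), such a trace is $O_\prec(N^{C\varepsilon})$. It gains a factor $N^{-1/2}$ if one insertion is a regular constant. A trace with a single bounded insertion is $O_\prec(N^\varepsilon)$.

We have $\frac d{dt}\Phi=\operatorname{Tr}(\dot{\mathbf S}_tR)$, where $R$ is the gradient of $\Phi$ in $\mathbf S_t$. By Lemma 4.1, the entries of $R$ and their derivatives of bounded order are $O_\prec(N^{C\varepsilon})$. Apply the cumulant expansion to $W$ and $W^\circ$.

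- Cumulants of order three and higher contribute $N^2N^{-3/2}N^{C\varepsilon}$.
- A contraction of $W$ with a link carries the factor $N\cdot N^{-1}\cdot\sqrt N$ and leaves traces with bounded insertions.
- The contractions of $W$ and $W^\circ$ with resolvents combine into the tensor of $\Gamma^\circ-\Gamma$, with prefactor $N$. If no trace with a single insertion is split off, the regular leg gains $N^{-1/2}$.

The remaining contractions combine with the derivative of the constant term. Together they insert $N(\Gamma^\circ-\Gamma)[g-\operatorname{Re}M_+]$ into a loop. By (4.12), this is $N$ times a regular constant of size $O_\prec(N^\varepsilon)$, up to an error $O_\prec(N^{1/2+\varepsilon})$. So this term is also $O_\prec(N^{1/2+C\varepsilon})$. ∎

### 5.2 Eigenvalues

In Sections 5.2 and 5.3 we take $\mathbf S=\mathbf S_{t_*}=V+\sqrt{t_*}W^\circ$. Choose orthonormal bases $u_{a,j}$ of the blocks such that

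$$N\mathbf Su_{a,j}=\omega^N_{a,j}u_{a^*,j}.$$

The $\omega^N_{a,j}$ are ordered by modulus and are nonnegative if $a\ne a^*$. The phases of the vectors are chosen uniformly at random. By Lemma 4.1,

$$|\omega^N_{a,j}|=\frac{\pi j}{2\rho_a}(1+o(1)),\qquad N^\delta\le j\le N^{1-\delta}. \tag{5.1}$$

**Lemma 5.2.**

1. *The $\omega^N_{a,j}$ converge jointly to the $\omega_{a,j}$ in finite-dimensional distributions.*
2. *For large fixed $y$, $\ \limsup_N\mathbb E\,|\langle P_aG(\mathrm iy/N)\rangle-\operatorname{Tr}P_aM_+|^2\lesssim y^{-2}$.*

*Proof.* (1) Condition on $V$, which satisfies Lemma 4.1. The blocks are then independent.

Let $a=a^*$. We use [20, Theorem 2.2] and the remark following it. Suppose that $\|V\|\le N^C$ and that the imaginary part of the Stieltjes transform of $V$ is of order one for $|\operatorname{Re}z|\le\ell$, $\eta_0\le\operatorname{Im}z\le10$. Suppose also that $\eta_0N^{c}\le t\le N^{-c}\ell^2$. Then the correlation functions of $V+\sqrt t\,\mathrm{GUE}$ at $0$, rescaled by the density of the free convolution, converge to those of the sine process. We apply this with $\eta_0=N^{-7/8}$ and $\ell=N^{-1/8}$. By Lemma 4.1 and subordination, the density at $0$ tends to $\rho_a/(\pi n_a)$.

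Let $a\neq a^*$. We must treat $A+\sqrt{t_*}Z$, where $A$ is a block of $V$ and $Z$ is Ginibre. Fix a small $\epsilon>0$. The increasingly ordered singular values of $A$ equal $\frac{\pi j}{2\rho_aN}(1+O(\epsilon))$ for $N^{1/20}\le j\le\epsilon N$. The same holds for an independent Ginibre matrix $A'$ with suitable variance.

In singular bases write $A=A_1\oplus A_2$, where $A_1$ carries the $\lfloor\epsilon N\rfloor$ smallest singular values. Up to factors $1+o(1)$, the smallest singular values of $A+\sqrt{t_*}Z$ are those of the Schur complement

$$A_1+\sqrt{t_*}Z_{11}-t_*Z_{12}(A_2+\sqrt{t_*}Z_{22})^{-1}Z_{21}.$$

Given $Z_{12}$ and $Z_{22}$, the noise here has i.i.d. Gaussian columns with covariance $1+O(t_*)$ times that of $\sqrt{t_*}Z_{11}$. Multiplying on the left by a matrix $1+o(1)$, we reduce to $\tilde A_1+\sqrt{t_*}Z_{11}$. The singular values of $\tilde A_1$ are those of $A_1$ up to factors $1+o(1)$. The same reduction applies to $(1\pm C\epsilon)A'$.

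Changing the $N^{1/20}$ smallest singular values within their range moves $\tilde A_1$ by $O(N^{3/40-1})$ in Hilbert–Schmidt norm. This changes the law of the sum by $O(N^{3/40}(Nt_*)^{-1/2})=o(1)$ in total variation. We may thus assume that all singular values of $\tilde A_1$ lie above those for $(1-C\epsilon)A'$, or that they all lie below those for $(1+C\epsilon)A'$.

Śniady's comparison theorem ([25], in the form stated in [3]) says that such an ordering of all singular values is preserved, under a suitable coupling, when a Ginibre matrix is added. Since $(1\pm C\epsilon)A'+\sqrt{t_*}Z$ is itself Ginibre, letting $\epsilon\downarrow0$ proves (1).

(2) In this part $M_\pm$, $\rho$, $K_0$ and $\Gamma$ refer to $\mathbf S_{t_*}$. Let $P=P_a+P_{a^*}$, and define the quadratic polynomial

$$Q(\zeta)=\operatorname{Tr}P\big(1-(K_0-\Gamma[M_++\zeta\rho])(M_++\zeta\rho)\big).$$

It vanishes at $0$ and at $-2\mathrm i$, because $M_\pm$ solve (3.1). Its leading coefficient is $\operatorname{Tr}PY\rho>0$. As $\operatorname{Im}\zeta_a\ge-1$, we have $|\zeta_a|+|\zeta_a|^2\lesssim|Q(\zeta_a)|$.

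By (4.12),

$$Q(\zeta_a)=\langle P(\mathbf S-K_0)G\rangle+\operatorname{Tr}P\Gamma[g]g+O_\prec(N^{-1/2}).$$

Multiply by $\overline{Q(\zeta_a)}$ and apply the cumulant expansion. The contraction with $G$ cancels the second term, and higher cumulants contribute $O_\prec(N^{-1/2})$. The contraction with $\overline Q$ is at most

$$C(1+|\zeta_a|)\,N^{-3}\|G\|\,\|PG\|_{\rm HS}^2\lesssim y^{-2}(1+|\zeta_a|)^2 .$$

Thus $\mathbb E|Q|^2\lesssim y^{-2}(1+\mathbb E|Q|)+o(1)$, which proves (2). ∎

### 5.3 Overlaps

Let $\xi(b)$ be the matrix of $\sqrt N\,b$ in the basis $u_{a,j}$. In this basis $\|A\|_w=\|w^{1/2}Aw^{1/2}\|_{\rm HS}$, where $w=((\omega^N)^2+1)^{-1/2}$ is diagonal and $\operatorname{Tr}w\prec1$.

The *window* $J$ consists of the indices $j\le J$, and a subscript $J$ denotes restriction to it. For $N^\delta\le J\le N^{1/40}$, (4.2) and (5.1) give

$$\|\xi(b)_J\|_{\rm HS}\prec J,\qquad \|\xi(b)_J\|\prec J^{1-1/32}. \tag{5.2}$$

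**Lemma 5.3 (Rotation invariance).** *Let $U=\bigoplus_aU_a$, where the $U_a$ are independent Haar unitaries on the window $J$, extended by the identity. For finitely many links, the laws of $(\omega^N,\xi)$ and $(\omega^N,U^*\xi U)$ are within $N^{-c}$ in total variation.*

*Proof.* Condition on $X$, so that the links are fixed. Rotating the bases by $U$ preserves $\omega^N$ and preserves Lebesgue measure on the blocks of $\mathbf S$. It changes $\mathbf S$ by a matrix $H$ supported on the window, with $\|H\|_{\rm HS}\prec J^{3/2}/N$ and $\operatorname{Tr}P_aH=0$. The logarithm of the Gaussian density changes by at most

$$\frac{CN}{t_*}\Big(\|H\|_{\rm HS}^2+\sqrt{t_*}\sum_a|\operatorname{Tr}P_aHW^\circ|\Big).$$

The block scalar part of $W^\circ$ does not contribute. By (5.2), its regular part has Hilbert–Schmidt norm $O_\prec(J/\sqrt N)$ on the window. So the change is $O_\prec(J^{5/2}(Nt_*)^{-1/2})=O_\prec(N^{-1/16})$. ∎

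Write

$$\mathcal R_y=\frac1N\operatorname{Re}G(\mathrm iy/N),\qquad \mathcal I_y=\frac1N\operatorname{Im}G(\mathrm iy/N).$$

For $y$ a small power of $N$ we have $\operatorname{Tr}P_a\mathcal I_y=\rho_a+O_\prec(y^{-1/2})$ and $\|\mathcal I_yw^{-1}\|_{\rm HS}\prec\sqrt y$. The next lemma identifies the contribution of the eigenvalues beyond a mesoscopic scale.

**Lemma 5.4.** *Let $y=N^\delta$ with $\delta$ small. With probability tending to one,*

$$\|\xi(b)\mathcal R_y\xi(b')-\nu(b,b')\|_w\le N^{-c}.$$

*Proof.* Take $J=y^{1/2}$. On the window, $|\mathcal R_y|\lesssim J^{-2}w$. Removing this part of $\mathcal R_y$ costs $O_\prec(J^{-2})$. Call the resulting product $\Xi$. Under the rotation of Lemma 5.3 it transforms as $U^*\Xi U$.

Put $\tilde w=((\omega^N)^2+J^2)^{-1/2}$. It is comparable to $J^{-1}$ on the window and to $w$ outside it. Since $|\mathcal R_y|\lesssim\tilde w$, the two bounds in (4.2) give

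$$\|\tilde w^{1/2}\Xi\,\tilde w^{1/2}\|_{\rm HS}\prec J^{-1/32}.$$

Let $\nu_a^N$ be the normalized trace of $\Xi_J$ in block $a$, and put $\nu^N=\sum\nu_a^NP_a$. By (4.11), $\nu^N\prec1$.

Now average over $U$. Each entry of $U^*\Xi U-\nu^N$ inside the window has second moment at most $CJ^{-2}\|\Xi_J\|_{\rm HS}^2$. An entry with exactly one index in the window has second moment equal to the average of the squared entries of $\Xi$ over that index. Since $\operatorname{Tr}w\prec1$, we get

$$\mathbb E_U\|U^*\Xi U-\nu^N\|_w^2\prec J^{-1/16}.$$

By Lemma 5.3, $\|\Xi-\nu^N\|_w\le J^{-1/40}$ with probability tending to one.

Finally test against $P_a\mathcal I_{y_0}$ with $y_0=J^{1/40}$. The error is $O_\prec(\sqrt{y_0}\,J^{-1/40})$. By (4.4), $\operatorname{Tr}P_a\mathcal I_{y_0}\Xi=\operatorname{Tr}P_a\nu(b,b')\rho+O_\prec(N^{-c})$. Hence $\nu^N=\nu(b,b')+O(N^{-c})$. ∎

**Lemma 5.5.** *Let $J'=N^\delta$ with $\delta$ small, and fix finitely many links. There is a coupling under which, with probability tending to one, all entries of $\xi(b)_{J'}$ are within $N^{-c}$ of those of $\beta^N(b)+\mathfrak g^N(b)$. Here $\beta^N(b)$ is a random block scalar. Conditionally on $\omega^N$, $\beta^N$ and a random covariance $\Sigma^N$, the arrays $\mathfrak g^N$ are Gaussian of the form (3.6), with right side $\Sigma^N$. In probability, $\beta^N\to0$ and $\Sigma^N$ converges to the right side of (3.6).*

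*Proof.* Apply Lemma 5.3 with $J=N^{1/40}$, and condition on the matrices before the rotation. Let $\beta^N$ consist of the normalized block traces of $\xi_J$, and put $\mathring\xi=\xi_J-\beta^N$.

The first $J'$ columns of $U_a$ have the law of $Z_a(Z_a^*Z_a)^{-1/2}$, where $Z_a$ is a $J\times J'$ Gaussian matrix with entry variance $1/J$. Moreover $Z_a^*Z_a=1+O_\prec(\sqrt{J'/J})$. So the corner of $U^*\mathring\xi U$ is close to that of $Z^*\mathring\xi Z$.

The entries of $Z^*\mathring\xi Z$ lie in the second Wiener chaos. Their covariance has the form (3.6), with

$$\Sigma^N=J^{-2}\operatorname{Tr}\big(P_a\mathring\xi(b)P_{a'}\mathring\xi(b')\big).$$

By (5.2), their fourth cumulants are $O_\prec(J^{-1/16})$. The multivariate fourth moment theorem [24, Section 6.2] bounds the distance to the Gaussian vector with the same covariance, for $C^2$ test functions, by a power of the dimension times a positive power of these cumulants. For small $\delta$, mollification and Strassen's theorem give the coupling.

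Take $y_0=(J')^{1/4}$. By (4.3), $\operatorname{Tr}P_a\mathcal I_{y_0}\xi(b)\prec N^{-c}$. The indices $j>J'$ contribute $O_\prec(y_0/\sqrt{J'})$ to this trace, and the Gaussian part contributes $O_\prec(y_0^{-1/2})$. Hence $\beta^N\to0$.

To identify $\Sigma^N$, consider the measure on $\mathbb R_+^2$ given by

$$J^{-2}\sum_{j,j'}|\xi(b)_{(a,j),(a',j')}|^2\,\delta_{(|\omega^N_{a,j}|/J,\ |\omega^N_{a',j'}|/J)}.$$

By (4.4), its integral against $\frac{y}{u^2+y^2}\frac{y'}{u'^2+y'^2}$ converges to $\sigma(P_abP_{a'},b^*)$ for all fixed $y,y'>0$. By the continuity theorem for Stieltjes transforms in $u^2,u'^2$, the measure converges vaguely to $\frac4{\pi^2}\sigma(P_abP_{a'},b^*)\,du\,du'$. Together with (5.1) and polarization, this gives the limit of $\Sigma^N$. ∎

### 5.4 Proof of Theorems 2.1 and 2.2

Put $\mathcal D^N=(N\mathbf S)^{-1}$ and $\mathcal D_y^N=\mathcal D^N-\mathcal R_y$. For a chain $\mathfrak c$ let

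$$\mathfrak c^N=(\mathcal D^N)^{\ell_0}\xi(b_1)\cdots\xi(b_k)(\mathcal D^N)^{\ell_k}.$$

We work on the event $\mathcal E=\{\min|\omega^N_{a,j}|\ge1/\log N\}$. On it, $|\mathcal D^N|\prec w$, and so $\|\mathfrak c^N\|_{\rm HS}\prec1$ by (4.11).

**Step 1: convergence of chains at $t=t_*$.** By Lemma 5.2(1), $\mathbb P(\mathcal E)\to1$. Let $J'$ be as in Lemma 5.5 and put $y_N=(J')^{1/2}$. Going from left to right, replace each factor $\mathcal D^N$ by $\mathcal D^N_{y_N}+\mathcal R_{y_N}$.

If the factor stands at an end of the chain, or is not the only factor between two links, the term with $\mathcal R_{y_N}$ is $O_\prec(y_N^{-1/2})$. This follows from $|\mathcal R_y|\lesssim\min(w,1/y)$. Otherwise Lemma 5.4 replaces $\xi\,\mathcal R_{y_N}\xi$ by $\nu$.

Outside the window $J'$ we have $|\mathcal D^N_{y_N}|\lesssim w/J'$, so we may restrict to that window and apply Lemma 5.5. Up to $o(1)$ in Hilbert–Schmidt norm, we obtain $\hat{\mathfrak c}_{y_N}$, formed with $\mathcal D^N_{y_N}$ and $\beta^N+\mathfrak g^N$.

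Define $|||A|||=\|A\|_{\rm HS}+\sum_a|\operatorname{Tr}P_aA|$. For trace class $A_i$ and Gaussian arrays of the form (3.6), Wick's formula gives

$$\mathbb E\|A_0\,\mathfrak g(b_1)A_1\cdots\mathfrak g(b_k)A_k\|^2_{\rm HS}\lesssim\prod_i|||A_i|||^2. \tag{5.3}$$

Indeed, each pairing yields a product of traces of the $A_i$, $A_i^*$ and $P_a$. A trace containing two or more of the $A_i,A_i^*$ is bounded by Hilbert–Schmidt norms. A trace containing only one is bounded by the second term of $|||\cdot|||$.

For fixed $y$, Lemma 5.2(2) shows that $\sum_j((\omega^N_{a,j})^2+y^2)^{-1}=O(1/y)$ in probability. It also shows that $\operatorname{Tr}P_a\mathcal R_y$ is within $O(1/y)$ of $\operatorname{Re}\operatorname{Tr}P_aM_+$ in probability. Lemma 4.1 gives the corresponding statement at $y_N$. Two conclusions follow.

- For fixed $y$, the operator $\mathcal D_y^N$ converges in distribution to $\mathcal D_y$ in trace norm.
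- For fixed $y'\ge y$ and for $y'=y_N$, we have $|||\mathcal D_y^N-\mathcal D_{y'}^N|||=O(y^{-1/2})$ in probability as $N\to\infty$.

Hence $\mathcal D_y$ is Cauchy in probability for $|||\cdot|||$. By (5.3), the limit $\hat{\mathfrak c}=\lim_y\hat{\mathfrak c}_y$ exists, which justifies (3.7). By (5.3) and Lemma 5.5, the $\mathfrak c^N$ converge jointly in distribution to the $\hat{\mathfrak c}$ in Hilbert–Schmidt norm.

**Step 2: return to $t=0$.** The loop $\operatorname{Tr}\hat G\hat G^*=\sum((\omega^N)^2+\kappa^2)^{-1}$ is tight at $t=t_*$. By Lemma 5.1 it is also tight at $t=0$, so $\mathbb P(\mathcal E)\to1$ there as well. In particular, $r(X)$ is defined and (3.5) holds at $X$ with probability tending to one.

On $\mathcal E$, the term $r_0$ and the chains of weight less than $\theta$ contribute $O_\prec(N^{-1/2})$ to $\mathcal T_N$ in Hilbert–Schmidt norm. The trace of a word in $\mathcal T_N,\mathcal T_N^*$ is then a sum of traces of products of the $\mathfrak c^N$ and their adjoints, separated by insertions $c^*\tilde c$. By (4.11), we may replace $c^*\tilde c$ by $\sum_a\varphi_a(c^*\tilde c)P_a$ at a cost $O_\prec(N^{-1/2})$. This is exactly the inner product used in (3.7).

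Replacing $\mathcal D^N$ by $\mathcal R_\kappa$ costs $O_\prec(\kappa^2)$ on $\mathcal E$, at both times. It turns the traces into linear combinations of loops. For $\varepsilon$ small enough, Lemma 5.1 shows that their joint limits at $t=0$ and $t=t_*$ agree. Together with Step 1 and Lemma 3.4, this proves Theorem 2.2.

**Step 3: polynomials and pencils.** Let $r=(p-E)^{-1}$. For a pencil, the block triangular form shows that $r$ has entries in $\mathfrak A$.

For a polynomial, consider an irreducible factor $f$. By linearization, $f\oplus1$ equals a full pencil, up to factors that are invertible over $\mathbb C\langle x\rangle$. Stable association preserves atoms [8, Section 3.2]. So all but one of the irreducible factors of this pencil are invertible over $\mathbb C\langle x\rangle$. The remaining factor $S$ satisfies $f\oplus1=A(S\oplus1)B$ with $A,B$ invertible over $\mathbb C\langle x\rangle$. Hence $S$ has the same type as $f$, and $f^{-1}\in\mathfrak A$.

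A factor of bulk type is not invertible at $s$, so $r$ does not have all its entries in $\mathfrak B$. Thus Theorem 2.2 applies. The operator $\mathcal T$ is self-adjoint, because $\operatorname{Tr}(\mathcal T_N-\mathcal T_N^*)^2=0$.

By Skorokhod's representation we may assume that all $\operatorname{Tr}\mathcal T_N^k$, $k\ge2$, converge almost surely. These are the moments of the measures $\sum\chi^2\delta_\chi$, where $\chi$ runs over the eigenvalues of $\mathcal T_N$. These measures have uniformly bounded support, so they converge weakly. Applying $\chi\mapsto1/\chi$ proves Theorem 2.1. ∎

## Appendix A. The Dyson equation of an irreducible pencil

A pencil of size $n$ is irreducible exactly when its compression to every pair of nonzero subspaces of total dimension at least $n$ is nonzero. Irreducibility and type are therefore preserved by adjoints and by equivalence.

**Lemma A.1.** *Let $S,S'$ be irreducible and $RS'=S\tilde R$ with constant $R,\tilde R$. Then $R$ and $\tilde R$ are both zero or both invertible, and the solutions form a space of dimension at most one. If $S$ is equivalent to $S^*$, then it is equivalent to a Hermitian pencil.*

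*Proof.* We have $S'(\ker\tilde R)\subset\ker R$ and $S(\operatorname{ran}\tilde R)\subset\operatorname{ran}R$. By fullness, $R$ and $\tilde R$ have the same rank. By irreducibility, they are zero or invertible. Two independent solutions would have a nonzero singular combination, which is impossible.

If $RS^*=S\tilde R$, then $(\tilde R^*,R^*)$ is also a solution. After a change of phase we get $\tilde R=R^*$, and $SR^*$ is Hermitian. ∎

*Proof of Proposition 3.1.* **Boundedness.** Let $S$ be irreducible of size $n$, and let $M=M(\mathrm i\eta)$ belong to the pencil $\begin{pmatrix}0&S\\S^*&0\end{pmatrix}$. Then $\operatorname{Im}M$ is block diagonal and $\operatorname{Re}M$ is block off-diagonal. Put

$$B=(\operatorname{Im}M)^{-1/2}\operatorname{Re}M\,(\operatorname{Im}M)^{-1/2},\qquad Q=(1+B^2)^{1/4}(\operatorname{Im}M)^{1/2}=Q_1\oplus Q_2 .$$

Then $M=Q^*UQ$ with $U=(B+\mathrm i)(1+B^2)^{-1/2}$ unitary. This is the balanced polar decomposition of [1].

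Let $\tilde\Gamma$ be the self-energy with coefficients $QK_\alpha Q^*$. Equation (3.1) gives

$$\tilde\Gamma[\operatorname{Im}U]\le\operatorname{Im}U,\qquad QK_0Q^*=\operatorname{Re}U+\tilde\Gamma[\operatorname{Re}U].$$

So the self-adjoint positive map $\tilde\Gamma$ has norm at most one, and all coefficients of $Q_1SQ_2^*$ are bounded uniformly in $\eta$.

Differentiating in $z$ and comparing at infinity shows that

$$\langle\log|\mathsf S-z|\rangle=-\log|\det M|+\tfrac12\operatorname{Re}\operatorname{Tr}M\Gamma[M].$$

The left side is bounded above for $|z|\le1$, and $\operatorname{Tr}M\Gamma[M]=\operatorname{Tr}U\tilde\Gamma[U]$ is bounded. Hence $|\det Q_1\det Q_2|\gtrsim1$.

Let $p_i$ and $q_i$ be the singular values of $Q_1$ and $Q_2$ in decreasing order. Irreducibility and compactness give $p_iq_j\lesssim1$ whenever $i+j\ge n$. The determinant bound then forces $p_iq_{n+1-i}\sim1$ for all $i$. Comparing with $p_iq_{n-i}\lesssim1$, we see that all $p_i$ are comparable, and so are all $q_i$. The two diagonal blocks of $\operatorname{Im}M$ have equal traces, and so do those of $\operatorname{Im}U$. Thus $p_i\sim q_i\sim1$, and $M(\mathrm i\eta)$ is bounded.

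If $S$ is of bulk type, there is a limit point $M_+$ with $\rho=\operatorname{Im}M_+\ne0$. From $\rho=M_+\Gamma[\rho]M_+^*$ we see that $\operatorname{ran}\rho$ is invariant under every $M_+K_\alpha$, $\alpha\ge1$. It is then also invariant under $M_+K_0=1+\sum(M_+K_\alpha)^2$. Its two components are nonzero, so irreducibility gives $\rho>0$.

For Hermitian $S$, the doubled pencil is unitarily equivalent to $S\oplus(-S)$, so the same conclusion holds for $S$ itself. Let $M_+$ be the direct sum of such limit points, and put $M_-=M_+^*$.

**Proof of (2).** The claim is invariant under block diagonal congruence, so we may assume $\Gamma[\rho]=1$. Then $\rho=M_iM_i^*=M_i^*M_i$. Put $R_1=\rho^{-1}R$ and $R_2=\Gamma[R]=M_1^{-1}RM_2^{-1}$. Expanding the square gives

$$\sum_{\alpha\ge1}\|\rho^{1/2}(R_1K_\alpha-K_\alpha R_2)\rho^{1/2}\|_{\rm HS}^2=\operatorname{Tr}R^*\rho^{-1}R-\operatorname{Tr}\rho R_2^*R_2=0 .$$

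So $R_1K_\alpha=K_\alpha R_2$ for $\alpha\ge1$. Now use $K_0=M^{-1}+\Gamma[M]$, first with $M=M_2$ and then with $M=M_1^*$. This yields

$$R_1K_0=\rho^{-1}RM_2^{-1}+\Gamma[M_1^{-1}R]=K_0R_2 .$$

Thus $R_1\mathsf S=\mathsf SR_2$, and $R_1$ is block scalar by Lemma A.1.

**Proof of (3).** If $R=M_+\Gamma[R]M_+$ satisfies the trace condition, then $R=A\rho$, where $A$ has equal coefficients at $a$ and $a^*$. Such an $A$ commutes with $M_\pm$ and with the $K_\alpha$. The equation becomes $AM_+YM_+^*=AM_+YM_+$, so $A\rho=0$. In finite dimension, this injectivity implies (3).

**Proof of (1).** Let $M'$ solve the Dyson equation at $z$ for $\mathsf S$ or a nearby pencil. Then $R=M'-M_+$ satisfies the trace condition, and

$$R=M_+\Gamma[R]M'+O(|z|+t_*)$$

as long as $M'$ is bounded. By (3), $\|R\|\lesssim\|R\|^2+|z|+t_*$ whenever $R$ is small. For each set $\{a,a^*\}$, continuity in the parameters, starting from the sequence that defines $M_+$, gives $\|R\|\lesssim|z|+t_*$. The same argument applied to the difference of the solutions at two points gives the Lipschitz bound. ∎

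## Appendix B. The cumulant expansion

We use the cumulant expansion in the form of [15], applied to the independent vectors $((X_\alpha)_{ij})_\alpha$. The term of order $l+1$ is $O(N^{-(l+1)/2})$ times the expectation of an $l$-th derivative $\partial_{ij}^l$ in these entries. The remainder involves derivatives at points where the entry $(i,j)$ has been rescaled.

Our bounds persist at such points. Indeed, changing one entry by at most $N^{-1/4}$ perturbs $\mathbf S$ and each $c\in\mathfrak B$ by a matrix $H$ of bounded rank. By Lemma 4.1, $\|DHD\|_{\rm HS}\prec N^{-1/4}$, so the resolvent expansion converges.

When taking expectations, we replace $T^{-1}$ by $(T-\mathrm iN^{-100})^{-1}$. This causes negligible errors and makes all quantities polynomially bounded. Bounds in the sense of $\prec$ then pass to expectations.

**Lemma B.1.** *In the setting of Proposition 4.2, under assumption (4.5), the implication (4.8) holds.*

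*Proof.* For $h\in\mathbb N$ write

$$\mathbb E|q|^{2h}=\mathbb E\,Uq^{h-1}\bar q^{\,h}+O_\prec\big(\Lambda'\,\mathbb E|q|^{2h-1}\big),$$

and expand in the explicit factor $X_\alpha$ in $U$. By the definition of $U$, the only second order terms left are contractions with another factor $q$ or $\bar q$. Each of them is $N^{-3}$ times a single trace.

If the contraction hits a resolvent, then by (4.7) this trace has at least $2k$ regular insertions and at most one other. The term is $O_\prec(N^{-3}(N\psi)^kN\Psi^2)=O_\prec(\Lambda^2\Psi^2)$. If it hits a link, there are $2k-2$ regular insertions and two bounded ones, and (4.6) gives the same bound.

Consider the terms of order $l+1\ge3$. The derivatives of $(\Omega_\alpha R)_{ji}$ and of $Nq$ are sums of products of entries, with indices in $\{i,j\}$, of matrices of two forms. These are $c$ and $c\,Gb\,G\cdots G\,c'$, with $c,c'\in M_m(\mathfrak B)$.

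Suppose such a matrix contains $e$ regular insertions. By Lemma 4.1 its entries are $O_\prec((N\psi)^{e/2})$. By (4.6) its Hilbert–Schmidt norm is $O_\prec(N\Psi(N\psi)^{e/2})$. Hence $(\Omega_\alpha R)_{ji}$ and its derivatives are $O_\prec(\sqrt N\Lambda)$, and the derivatives of $q$ are $O_\prec(\Lambda)$. The term of order $l+1$ is therefore stochastically dominated by

$$N^{1-l/2}\sum_{e=1}^{l+1}\Lambda^e\,\mathbb E|q|^{2h-e}.$$

For $l\ge3$ we have $N^{1-l/2}\le\Psi^{(l+1)/4}$. For $l=2$ and $i\ne j$, the index $i$ occurs exactly three times. So at least one factor is an off-diagonal entry, and Cauchy–Schwarz in $(i,j)$ gains a factor $\Psi$. The terms with $i=j$ gain a factor $N^{-1}$.

Truncating the expansion at a sufficiently high order, we obtain

$$\mathbb E|q|^{2h}\prec\sum_{e=1}^{2h}(\Lambda'+\Lambda\Psi^{1/4})^e\,\mathbb E|q|^{2h-e}.$$

The inequalities of Young and Markov give (4.8). ∎
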